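# $k$-apices of minor-closed graph classes in single-exponential linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph is a *$k$-apex* of a class $\mathcal G$ if deleting at most $k$ of its vertices yields a member of $\mathcal G$. For every minor-closed class $\mathcal G$, we give a deterministic algorithm that finds such a set of vertices in an $n$-vertex graph, or reports that none exists, in time $2^{O(k)}\cdot n$. The best previous bounds were $2^{O(k^{16})}\cdot n^2$ and $f(k)\cdot n^{1+o(1)}$. The dependence on $k$ is optimal under the Exponential Time Hypothesis. To our knowledge, it is new even when $\mathcal G$ is the class of planar graphs.

## 1 Introduction

Many graph modification problems ask how many vertices stand between a graph and a prescribed class $\mathcal G$. Vertex Cover, Feedback Vertex Set, and Vertex Planarization are all instances of the following problem.

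> **Vertex Deletion to $\mathcal G$**
>
> **Input:** An $n$-vertex graph $G$ and an integer $k\ge0$.
>
> **Objective:** Return a set $S$ of at most $k$ vertices with $G-S\in\mathcal G$, or report that there is none.

The problem is NP-hard for every non-trivial hereditary class [LY80]. For minor-closed classes it is fixed-parameter tractable by the work of Robertson and Seymour [RS95, RS04].

Sau, Stamoulis, and Thilikos [SST22] solved it in time $2^{\mathsf{poly}(k)}\cdot n^3$, where the degree of the polynomial depends on $\mathcal G$. Morelle, Sau, Stamoulis, and Thilikos [MSST24] lowered $n^3$ to $n^2$. Gorsky, Seweryn, and Wiederrecht [GSW26] then made the degree independent of $\mathcal G$, reaching $2^{O(k^{16})}\cdot n^2$. In another direction, the minor test of Korhonen, Pilipczuk, and Stamoulis [KPS24] gives time $f(k)\cdot n^{1+o(1)}$ for some function $f$.

Better dependencies on $k$ were known for particular classes:

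- $2^{O(k)}\cdot n^{O(1)}$ for classes of bounded treewidth [FLMS12, KLP+16];
- $2^{O(k\log k)}\cdot n$ for planar graphs [JLS14];
- $2^{O(k^2\log k)}\cdot n^{O(1)}$ for graphs of bounded genus [KP19].

**Our results.** We obtain a single-exponential dependence on $k$ and a linear dependence on $n$ simultaneously. Hidden constants depend only on $\mathcal G$.

**Theorem 1.** *For every minor-closed class $\mathcal G$, Vertex Deletion to $\mathcal G$ can be solved deterministically in time $2^{O(k)}\cdot n$.*

Under the Exponential Time Hypothesis, no infinite proper minor-closed class admits time $2^{o(k)}\cdot n^{O(1)}$ [Kom18]. For $k=0$, Theorem 1 says that every minor-closed class can be recognized in linear time. Its main ingredient is the following result.

**Theorem 2.** *For every minor-closed class $\mathcal G$, Vertex Deletion to $\mathcal G$ can be solved in time $2^{O(w+k)}\cdot n$, given a tree decomposition of width $w$ with $O(n)$ nodes.*

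**Our techniques.** The dynamic programming algorithm of Baste, Sau, and Thilikos [BST23] has $2^{O(w\log w)}$ states per bag. We show that, in a fixed graph, only $2^{O(w+k)}$ states can be reached with $k$ deletions. To do so, we encode many partial solutions together, so that they share the cost of naming the boundary vertices. States are compared by means of constant-size local moves and permutation groups.

To reach treewidth $O(k)$, we use the irrelevant vertex technique [RS95] without homogeneous walls. Instead, we cut a ring of a flat wall down to a constant number of paths, using the combing theorem of Golovach, Stamoulis, and Thilikos [GST23a] and Ramsey's theorem. This gives time $2^{O(k)}\cdot n^{O(1)}$. For linear time, we first shrink the graph to $2^{O(k)}$ vertices by reducing many small pieces in each round.

Several ingredients have earlier origins. Lemma 12 adapts the linear bound on representatives from [BST23], together with its proof strategy. Finite systems of local reductions go back to [ACPS93]. Choosing among disjoint rings one that avoids the solution follows [MS12], and marking representative partial solutions follows [FLP+20, GST23b].

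**Organization of the paper.** Section 2 contains definitions and Section 3 treats flat walls. Section 4 develops local moves. We prove Theorem 2 in Section 5 and Theorem 1 in Section 6. Section 7 lists some open questions.

## 2 Definitions and preliminary results

We first pass to an annotated problem and then introduce boundaried graphs.

### 2.1 Restating the problem

We may assume that $\mathcal G$ is neither empty nor the class of all graphs. By [RS04], there is a finite set $\mathcal T$ of graphs such that $G\notin\mathcal G$ if and only if $G$ contains a subdivision of a member of $\mathcal T$. Membership in $\mathcal G$ can be tested in polynomial time [RS95].

**Some conventions.** Fix $h$ with $K_h\notin\mathcal G$. Fix an integer $\delta\ge h$ such that $|E(G)|\le\delta|V(G)|$ for all $G\in\mathcal G$, and set $\gamma=3\delta$. Degrees of polynomials may depend on $\mathcal G$. Finite tables that depend only on $\mathcal G$ are part of the algorithms.

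From now on, $k\ge1$ is an upper bound on the budget. An *instance* is a triple $(G,U,k')$, where $0\le k'\le k$ and $U\subseteq V(G)$ is a set of *forbidden* vertices. A *solution* is a set $S\subseteq V(G)\setminus U$ with $|S|\le k'$ and $G-S\in\mathcal G$.

A second instance is a *refinement* of the first if all its solutions solve the first. The refinement is *safe* if it has a solution whenever the first instance does.

### 2.2 Preliminaries

For $I\subseteq V(G)$, the set $N(I)$ consists of the vertices outside $I$ that have a neighbor in $I$. A vertex set is *connected* if it induces a non-empty connected graph. When $v$ is *contracted into* a neighbor $u$, the resulting vertex keeps the name $u$.

**Boundaried graphs.** A *boundaried graph* is a pair $(G,B)$ with $B\subseteq V(G)$, considered up to isomorphisms fixing $B$ pointwise. The *piece* $G\langle I\rangle$ has vertex set $I\cup N(I)$, the edges of $G$ with an end in $I$, and boundary $N(I)$.

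We call $(G_1,B)$ and $(G_2,B)$ *equivalent* if
$$(G_1\cup H)-D\in\mathcal G\iff(G_2\cup H)-D\in\mathcal G$$
for every $D\subseteq B$ and every graph $H$ that meets $G_1$ and $G_2$ only in $B$. For each $B$ there are finitely many equivalence classes. This is the standard finite-index property of minor containment (see [BST23]), applied once for every $D$. So, for bounded $|B|$, a constant number of membership tests determines the class.

Deleting an edge, deleting a non-boundary vertex, or contracting a non-boundary vertex into a neighbor replaces each $(G\cup H)-D$ by a minor. This gives the *sandwich property*: if a sequence of such operations preserves the equivalence class, then so does every initial part of it. In particular, if deleting $v$ preserves the class, then so does contracting $v$ into any neighbor.

**Tame graphs.** We call $(G,B)$ *tame* if $G-B\in\mathcal G$ and every minor $M$ of $G$ obtained without identifying two vertices of $B$ has at most $\gamma|V(M)|$ edges. Tameness is preserved by taking such minors and by enlarging $B$. If deleting at most $h$ vertices of $B$ yields a member of $\mathcal G$, then $(G,B)$ is tame.

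**Lemma 3.** *Let $(G,B)$ be tame and let $\mathcal K$ be a family of disjoint connected sets in $G-B$.*

1. *At most $\gamma|B|$ members of $\mathcal K$ have more than $\gamma$ neighbors in $B$.*
2. *The sum of $|N|+1$ over the distinct sets $N=N(K)\cap B$, with $K\in\mathcal K$, is $O(|B|+1)$.*

*Proof.* Contracting any $p$ members shows that their numbers of neighbors in $B$ sum to at most $\gamma(p+|B|)$. This proves (1), and reduces (2) to counting the distinct sets $N$.

Process the members one at a time. If $N(K)\cap B$ contains two vertices that are not yet adjacent, contract $K$ into one of them. This happens at most $\gamma|B|$ times. Every other set $N$ is a clique of the resulting graph on $B$. That graph is $2\gamma$-degenerate, so it has $O(|B|+1)$ cliques. ∎

**Lemma 4.** *Let $f:\mathbb N_{\ge1}\to\mathbb R_{\ge0}$ and $c\ge1$. Suppose that, for every large $x$, there are $b\ge0$ and integers $x_1,\dots,x_p\in[1,3x/4]$ with*
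$$b+\sum_i x_i\le x+cx^{4/5}\qquad\text{and}\qquad f(x)\le c(b+x^{4/5})+\sum_i f(x_i).$$
*Then $f(x)=O(x)$.*

*Proof.* Let $g(y)$ be the maximum of $c$ and all ratios $f(x)/x$ with $x\le y$. For large $y$, the hypothesis gives $g(4y/3)\le(1+2cy^{-1/5})\,g(y)$. The product of these factors over $y=(4/3)^j$ converges. ∎

## 3 Flat walls

In Subsection 3.1 we isolate the properties of flat walls that we need. In Subsection 3.2 we find flat walls with additional properties, and in Subsection 3.3 we show how to cut them.

### 3.1 Walls and charts

An *$r$-wall*, or wall of *height* $r$, is a subdivision of the hexagonal grid with $r$ horizontal and $r$ vertical paths, as in [SST22]. Its *perimeter* is its outer cycle. Its *layers* $C_0,C_1,\dots$ are the nested cycles obtained by repeatedly peeling off the perimeter. Heights are tacitly rounded up to odd numbers that are at least five.

Subwalls are always formed by consecutive horizontal and vertical paths. A subwall is *inner* if it avoids the perimeter. Height $O(r\sqrt p)$ suffices for a wall to contain $p$ disjoint inner $r$-subwalls.

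**Charts.** A *chart* of $G$ is a pair $(W,K)$, where $K$ is a connected induced subgraph of $G$, $W$ is a wall in $K$, and only perimeter vertices of $W$ have neighbors outside $K$. Its height is that of $W$.

A chart also comes with a set of *ground vertices* of $K$, placed at distinct points of the sphere, and a decomposition of $K$ into edge-disjoint subgraphs called *flaps*. Each flap is assigned a closed disk, subject to three conditions:

- A flap has at most three ground vertices, called its *base*, and they lie on the boundary of its disk.
- Two flaps share only ground vertices, and their disks meet only in these vertices.
- No flap contains a cycle of $W$.

The edges of $W$ in a flap, if there are any, form a forest with all leaves in the base. They therefore form a path or a subdivided claw. Drawing each of these trees in its disk gives the usual drawing of $W$, since a wall has a unique embedding in the sphere. For every cycle $C$ of $W$:

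$(\ast)$ *No path of $K-V(C)$ joins ground vertices on different sides of $C$.*

Indeed, a flap containing an edge of $C$ has at most one base vertex off $C$. The disk of any other flap meets $C$ only in base vertices, so its remaining base vertices lie on one side of $C$.

**Zones.** Let $W'$ be an inner subwall with perimeter $C$. Its *zone* consists of $V(C)$ and the vertices of all components of $K-V(C)$ that do not contain the perimeter of $W$. A zone is connected, and it contains every connected set that meets it and avoids $C$.

**Observation 5.** *The zone $Q$ of $W'$ meets $W$ exactly in $V(W')$, and $(W',G[Q])$ is a chart of $G$. Disjoint inner subwalls have disjoint zones. An inner subwall of $W'$ has the same zone in both charts, and this zone lies in $Q\setminus V(C)$.*

*Proof.* Both $W'-V(C)$ and $W-V(W')$ are connected and contain a cycle, hence a ground vertex. So $(\ast)$ gives the first assertion. We obtain the new chart by restricting the flaps and shrinking their disks. In the last two assertions, the other zone is connected and avoids $C$. It therefore lies in the same component of $K-V(C)$ as its subwall. ∎

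The next proposition collects the linear grid theorem and the Flat Wall Theorem.

**Proposition 6.** *There are constants $c$ and $a\ge1$ such that the following can be done in polynomial time for $K_{h+\gamma}$-minor-free graphs $G$.*

1. [DH08, DHK05] *Given $r$, find an $r$-wall or a tree decomposition of width at most $cr$.*
2. [KTW18, SST24] *Given a wall of height at least $cr$, find a set $A$ with $|A|\le a$ and a chart of $G-A$ of height $r$ whose wall is a subgraph of the given wall.*

In [SST24], the output of (2) is a flatness pair whose wall agrees with a subwall of the input except for its perimeter. Its compass, taken connected, is a chart. To check the third condition, note that a cycle of the wall uses edges of two horizontal paths. Along these it has four disjoint paths to pegs, which are ground vertices, so it cannot lie in a flap. Discarding the outer layer gives (2).

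By (1), an $n$-vertex member of $\mathcal G$ has treewidth $O(\sqrt n)$.

### 3.2 Finding suitable charts

**Lemma 7.** *Let $G\in\mathcal G$ and $|A|\le a$, and let $(W,K)$ be a chart of $G-A$ of height $r+2$. In polynomial time, one can find a set $A'$ with $|A'|\le a$, a chart $(W',K')$ of $G-A'$ of height $r$ with $K'\subseteq K$, and a tree decomposition of $K'$ of width $O(r)$.*

*Proof.* Let $Q$ be the zone bounded by $C_1$. Apply Proposition 6(1) to $G[Q]$, asking for a wall of suitably large height $O(r)$. If we obtain a decomposition, we return the chart on $Q$.

Otherwise, apply Proposition 6(2) in $G$ to the wall found. We get a set $A'$ and a chart of $G-A'$ whose wall lies in $G[Q]$ and has $2a+1$ disjoint inner $(r+2)$-subwalls.

The set $(A\cup V(C_0))\setminus A'$ is a union of at most $2a$ connected sets avoiding the new wall. Each of them meets at most one of the $2a+1$ zones. So some zone avoids $A\cup V(C_0)$. It is connected and meets $Q$, hence lies in $K-V(C_0)$. We repeat with this strictly smaller chart. ∎

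**Lemma 8.** *There is a constant $c$ with the following property. Given $G\in\mathcal G$, $B\subseteq V(G)$, and more than $|B|$ disjoint $cr$-walls of $G$, one can find in polynomial time a set $A$ with $|A|\le a$ and a chart of $G-A$ of height $r$ that avoids $B$.*

*Proof.* Let $p$ be the number of walls and set $M=a+2+2\delta(3a+4)$. From the $i$-th wall, Proposition 6(2) gives a set $A_i$ and a chart of $G-A_i$ whose wall $W_i$ has $M$ disjoint inner $r$-subwalls. Suppose that all $Mp$ zones meet $B$.

Let $T=B\cup\bigcup_iA_i$, so $|T|\le(a+1)p$. The walls are disjoint and subcubic, so the graphs $W_i-T$ have at most $p+2|T|$ components in total. Grow these components to maximal disjoint connected sets of $G-T$. Call these sets and the singletons of $T$ *cells*. There are at most $(3a+4)p$ cells, and hence at most $2\delta(3a+4)p$ ordered pairs of adjacent cells.

At least $Mp-|T|$ of the subwalls avoid $T$. Consider one of them, in $W_i$, with zone $Q$. The subwall lies in a single cell $V$. Since $Q$ is connected and meets $B$, some vertex of $Q\setminus V$ is adjacent to $V$. By maximality, this vertex belongs to a cell $V'$.

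Either $V'$ is a singleton, or it avoids $A_i$ and the perimeter of the subwall. In both cases $V'\subseteq Q$. Now $V$ determines $i$, and then $V'$ determines $Q$. Thus $Mp-|T|\le2\delta(3a+4)p$, a contradiction. ∎

### 3.3 Pinching a ring

Let $(W,K)$ be a chart of $G-A$, where $A$ may be large. Set $V_0=V(K)$, and let $V_i$ be the zone bounded by $C_i$. A *ring* is a set $V_i\setminus V_j$ with $i<j$. Rings are connected, because each vertex of the ring reaches $C_0$ while avoiding $V_j$, and therefore reaches $C_i$ inside the ring.

Suppose that the height is at least $2\rho+q+5$. The *rails* are the initial segments of $q$ middle vertical paths, running from $C_0$ down to $C_\rho$. For $0<i<\rho$, *pinching at $C_i$* deletes the vertices of $C_i$ that are not on rails, and all non-rail edges of $G$ incident with $C_i$.

Let $Z_i$ consist of the first vertex of each rail on $C_i$. After pinching at $C_i$, what remains of $V_i\setminus Z_i$ has its neighborhood in $Z_i\cup A$.

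We use the following special case of the combing theorem.

**Proposition 9** [GST23a]**.** *For every $\ell$ there are $\mu$ and $q$ with the following property. Let a subgraph of a graph $J$ be drawn in a closed annulus $\Lambda$, and let it contain every edge of $J$ with an end in the interior of $\Lambda$. Suppose that the drawing contains $2\mu+1$ disjoint nested cycles, the first and last bounding $\Lambda$, and $q$ disjoint paths, called rails, each meeting every cycle in a non-empty path.*

*Then any family of at most $\ell$ disjoint paths of $J$ with no end in $\Lambda$ can be replaced by disjoint paths of $J$ that join the same pairs of ends and use only the rails in the closed annulus spanned by the three middle cycles.*

**Lemma 10.** *For every $d$ there are $q$ and $\rho$ with the following property. Let $(W,K)$ be a chart of $G-A$ of height at least $2\rho+q+5$, and suppose that $R=V_0\setminus V_\rho$ has at most $d$ neighbors in $A$. Then there is an index $0<i<\rho$ such that pinching at $C_i$ preserves the equivalence class of $(G,V(G)\setminus R)$. It can be found in polynomial time from the chart and $G\langle R\rangle$.*

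*Proof.* Let $A'=A\cap N(R)$. For a subdivision $M$ of a member of $\mathcal T$, let $T$ consist of its branch vertices and its vertices in $A'$. Set $T^+=T\cup N_M(T)$. Then $|T^+|\le\ell$ for a constant $\ell$ depending only on $d$ and $\mathcal G$. Take $\mu$ and $q$ from Proposition 9. The *window* of an index $i$ is the ring $V_{i-\mu-3}\setminus V_{i+\mu+4}$.

*Choosing the layer.* Take many indices whose windows are disjoint and lie in $V_1\setminus V_\rho$. For two of them, $i<j$, pinch at both $C_i$ and $C_j$. Let $G_{i,j}$ be the piece on the surviving vertices of $V_i\setminus(V_j\cup Z_i)$, with its boundary extended to $Z_i\cup Z_j\cup A'$.

Color the pair $\{i,j\}$ by the equivalence class of $G_{i,j}$, naming the vertices of $Z_i$ and of $Z_j$ by their rails. The number of colors does not depend on $\rho$. For large $\rho$, Ramsey's theorem gives a monochromatic set of $2\ell+5$ indices. We return its median $i^*$.

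Let $G^*=(G\cup H)-D$, where $H$ and $D$ avoid $R$. Suppose that $G^*$ contains a subdivision $M$ as above. We must show that $G^*$ stays outside $\mathcal G$ after pinching at $C_{i^*}$. Call an index *clean* if its window avoids $T^+$.

*Rerouting in a clean window.* Let $i$ be clean, and let $\Lambda$ be the closed annulus between $C_{i-\mu}$ and $C_{i+\mu}$. Consider a flap $F$ whose disk meets $\Lambda$.

Every layer meeting this disk contains a base vertex of $F$. The disk thus meets at most three layers, and lies strictly between $C_{i-\mu-3}$ and $C_{i+\mu+3}$. Each vertex of $F$ is joined within $F$ to the base. By $(\ast)$, the flap lies in $V_{i-\mu-3}$. It also avoids $V_{i+\mu+4}$, since that set is connected, avoids $C_{i+\mu+3}$, and has a ground vertex inside this layer. So $F$ lies in the window.

The graph $M-T$ consists of at most $\ell$ paths with ends in $T^+$. Let $L$ be the union of the non-trivial ones. The edges of $L$ in $F$ form at most one path $P$, whose ends are base vertices.

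Take the tree formed by the edges of $W$ in $F$, and remove from it the third base vertex if $P$ avoids that vertex. Each remaining component contains an end of $P$. Shortcut $P$ through these components. The new path leaves the tree along at most one subpath, internally disjoint from the tree. This subpath can be added to the drawing inside the disk of $F$.

Do this in every such flap. Proposition 9 then applies to the union of $L$ with the layers and rail segments in $\Lambda$. It yields a subdivision with the same set $T^+$ that survives pinching at $C_i$. All new vertices and edges lie in the window, so we can treat several clean windows in turn.

*Moving the cut.* At most $\ell$ indices are not clean. Hence the monochromatic set has clean indices $i<j<i^*<j'$. By the above, $G^*$ pinched at $C_i,C_j,C_{j'}$ is not in $\mathcal G$.

In this graph, replace $G_{i,j}$ by the equivalent $G_{i,i^*}$, and then $G_{j,j'}$ by the equivalent $G_{i^*,j'}$. The result is not in $\mathcal G$. It is isomorphic to $G^*$ pinched at $C_i,C_{i^*},C_{j'}$, which is a subgraph of $G^*$ pinched at $C_{i^*}$. ∎

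We call this operation *pinching $R$*. It deletes at least one vertex, and the resulting graph $G'$ satisfies
$$G-S\in\mathcal G\iff G'-S\in\mathcal G\qquad\text{whenever }S\cap R=\emptyset.\tag{1}$$

## 4 Auxiliary algorithmic and combinatorial results

In Subsection 4.1 we find small pieces that are much larger than their boundaries. In Subsection 4.2 we use them to define the states of the dynamic programming.

### 4.1 Finding pieces with small boundary

We use two known results on $K_t$-minor-free graphs with $n$ vertices and $m$ edges.

- [KPR93] In time $t^{O(1)}(n+m)$, one can delete at most $\eta m$ edges so that any two vertices that remain connected have distance $t^{O(1)}/\eta$ in the original graph.
- [AST90] Given vertex weights, in time $t^{O(1)}\sqrt n\,(n+m)$ one can find at most $t^{3/2}\sqrt n$ vertices whose removal leaves components of at most half the total weight.

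**Lemma 11.** *There is a constant $c_0$ with the following property. Let $\alpha\ge2$, and let $(G,B)$ have $n\ge\alpha^{c_0}(|B|+1)$ vertices. Assume that either $(G,B)$ is tame, or $B=\emptyset$, $G$ is a $k$-apex of $\mathcal G$, and $\alpha\ge2^k$.*

*Then in time $\alpha^{O(1)}n$ one can find pairwise disjoint, non-adjacent sets $I\subseteq V(G)\setminus B$ covering at least $n/4$ vertices, such that*
$$\alpha(|N(I)|+1)<|I|\le\alpha^{c_0},\qquad|N(I)\cap B|\le\gamma,$$
*and every component of $G[I]$ has neighborhood $N(I)$.*

*Proof.* Let $t=h+\lceil\log_2\alpha\rceil$. The graph $G-B$ is $K_t$-minor-free, and its minors have average degree $O(t)$. Set $\varepsilon=\varepsilon_0\alpha^{-3}$ for a small constant $\varepsilon_0$. We first find a set $Y$ with $|Y|\le\varepsilon n$ such that every component of $G-B-Y$ has at most $\sigma=\alpha^{O(1)}$ vertices.

Put into $Y$ the vertices whose degree in $G-B$ exceeds a suitable $\Delta=O(t/\varepsilon)$. Apply [KPR93] to the rest, and put one end of each deleted edge into $Y$. This uses at most $2\varepsilon n/3$ vertices and leaves components of size $2^{\alpha^{O(1)}}$.

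We split these components recursively, using the contraction idea of [RW09]. Using a spanning tree, partition a component with $s$ vertices into connected sets of size between $\sqrt s$ and $O(\Delta\sqrt s)$. Contract these sets, weight them by size, and apply [AST90]. In time $\alpha^{O(1)}s$, this gives a balanced separator with $O(\Delta t^{3/2}s^{3/4})$ vertices.

Stop at size $\sigma$. The recursion has depth $\alpha^{O(1)}$ and removes $O(\Delta t^{3/2}n/\sigma^{1/4})$ vertices. This is at most $\varepsilon n/3$ for a suitable $\sigma=\alpha^{O(1)}$.

Now discard the at most $\gamma|B|$ components of $G-B-Y$ that have more than $\gamma$ neighbors in $B$. Group the others by their neighborhood $N$. By Lemma 3, the sum of $|N|+1$ over the groups is $O(\alpha^2(|B|+|Y|+1))$. In the $k$-apex case, apply the lemma after deleting the $k$ apices: they meet at most $k$ components, and they extend any other neighborhood in at most $2^k$ ways.

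In each group, greedily form minimal unions $I$ of components with $|I|>\alpha(|N|+1)$. At most $\alpha(|N|+1)$ vertices of the group are left over. So at least $n/4$ vertices are covered when $\varepsilon_0$ is small and $c_0$ is large.

Finally, if $I$ has $p$ components, contracting them gives a $K_{p,|N|}$. Hence $\min(p,|N|)\le2\gamma+t$. Since $|I|\le\min(p\sigma,\ \alpha(|N|+1)+\sigma)$, we obtain $|I|=\alpha^{O(1)}$. ∎

### 4.2 Local moves

A boundaried graph is *reducible* if its equivalence class is preserved by deleting some non-boundary vertex, or by contracting some edge between non-boundary vertices.

**Lemma 12.** *There are constants $c_1,c_2$ such that every tame $(G,B)$ with more than $c_2(|B|+1)$ vertices has a set $I\subseteq V(G)\setminus B$ for which $G\langle I\rangle$ is reducible and has at most $c_1$ vertices.*

*Proof.* Let $f(x)$ be the supremum of the orders of irreducible $K_{h+\gamma}$-minor-free boundaried graphs with at most $x$ boundary vertices.

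We first show that $f(x)$ is finite. Otherwise there is an infinite sequence of such graphs, of increasing order, with the same boundary, the same edges on the boundary, and the same equivalence class. Label each non-boundary vertex by its set of boundary neighbors. Graphs with finitely many labels are well-quasi-ordered by labelled minors [RS10]. So an earlier graph arises from a later one by deletions and by contractions outside the boundary. By the sandwich property, the later graph is reducible, a contradiction.

Next, every graph counted by $f(x)$ has treewidth $O(\sqrt x)$. Otherwise Proposition 6 gives a chart with $x+1$ disjoint inner subwalls, each high enough for Lemma 10 with $d=a$. One of their zones avoids the boundary. Pinching there shows, by the sandwich property, that the graph is reducible.

Such a graph therefore has a separation of order $O(\sqrt x)$ with at most $2x/3$ boundary vertices strictly on each side. Both sides are irreducible once the separator is added to their boundaries. Lemma 4 gives $f(x)=O(x)$.

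Apply Lemma 11 to $(G,B)$ with a large constant $\alpha$. A resulting piece contains at most $\gamma$ vertices of $B$, so it is $K_{h+\gamma}$-minor-free. It has bounded size and is too large to be irreducible. ∎

**Moves and similarity.** A *move* on $(G,B)$ chooses a set $I\subseteq V(G)\setminus B$ with $|I\cup N(I)|\le c_1$. It then deletes a vertex of $I$, or contracts one into a neighbor, provided that this preserves the equivalence class of $G\langle I\rangle$. All moves can be listed in polynomial time.

Two boundaried graphs are *similar* if they are connected by a sequence of moves and inverse moves. Similar graphs are equivalent. Similarity is preserved by gluing a graph along the boundary and by shrinking the boundary, because these operations do not change the pieces $G\langle I\rangle$.

A *state* is the similarity class of a boundaried graph $(G,B)$ with $G\in\mathcal G$. By Lemma 12, every state has a member with $O(|B|+1)$ vertices and edges. Hence:

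$(\ast\ast)$ *There are $2^{O(x\log x)}$ states whose boundary lies in a given set of size $x\ge2$.*

**Lemma 13.** *Similarity of two members of $\mathcal G$ with boundary $B$ and at most $c_2(|B|+1)$ vertices can be decided in time $2^{O(|B|+1)}$.*

*Proof.* Let $M=c_2(|B|+2c_1+1)$. We claim that two such graphs, if similar, are connected through graphs with at most $M$ vertices.

Every move removes exactly one vertex. So if a connecting sequence exceeds $M$ vertices, a largest graph $G$ in it occurs as $G_1\leftarrow G\to G_2$. Add the vertices of the two pieces used by these moves to $B$, and apply Lemma 12. We obtain a move $G\to G_3$ whose set $I$ is disjoint from, and non-adjacent to, the other two sets. It commutes with both moves, which gives
$$G_1\to G_{13}\leftarrow G_3\to G_{23}\leftarrow G_2.$$
All these graphs are smaller than $G$. Repeating the replacement proves the claim.

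There are $2^{O(M)}$ unlabelled members of $\mathcal G$ with at most $M$ vertices [AFS12]. Isomorphism of vertex-colored members of $\mathcal G$ is decidable in polynomial time [Pon91], and so generators of their automorphism groups can also be computed. Adding one vertex at a time in all possible ways, we list these graphs in time $2^{O(M)}$. We then keep one representative $R$ for each of their versions with boundary $B$, up to permutations of $B$. Write $\pi R$ for $R$ with its boundary renamed by $\pi$.

Build a digraph on the representatives. For each move on $R$, write its result as $\pi R'$ and add an arc from $R$ to $R'$ labelled $\pi$. Add loops at $R$ labelled by generators of $\{\pi:\pi R=R\}$.

By the claim, $R$ is similar to $\pi R'$ exactly when $\pi$ is the product of the labels along a walk from $R$ to $R'$, where backward arcs contribute inverses. The products along closed walks at $R$ form a group, generated by the fundamental cycles of a spanning tree. The products along walks from $R$ to $R'$, if there are any, form a coset of this group. Membership in the coset can be tested in time polynomial in $|B|$ and the number of generators [FHL80]. ∎

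## 5 The bounded treewidth case

In Subsection 5.1 we bound the number of reachable states, and in Subsection 5.2 we derive Theorem 2. When $B$ is understood and $G-S\in\mathcal G$, we write $[G-S]$ for the state of $(G-S,B\setminus S)$. This state determines $S\cap B$.

### 5.1 Counting reachable states

A boundary vertex may have neighbors in many parts of the graph, so boundary size does not split well along separators. We use the following measure instead.

**Load.** Let $(G,B)$ be tame, and let $\mathcal K$ be a family of disjoint connected sets in $G-B$. Let $e(\mathcal K)$ be the number of adjacent pairs of members, plus $\sum_{K\in\mathcal K}|N(K)\cap B|$. The *load* of $(G,B)$ is
$$\lambda(G)=\max_{\mathcal K}\big(e(\mathcal K)-\gamma|\mathcal K|\big).$$
Tameness gives $0\le\lambda(G)\le\gamma|B|$. Contracting an edge of $G-B$ does not increase the load. For connected $I\subseteq V(G)\setminus B$, we have $\lambda(G\langle I\rangle)\ge|N(I)|-\gamma$.

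If $Y\subseteq V(G)\setminus B$ and $I_1,\dots,I_p$ are distinct components of $G-B-Y$, then
$$\sum_i\lambda(G\langle I_i\rangle)\le\lambda(G)+\gamma|Y|.\tag{2}$$
To see this, combine optimal families of the pieces with the singletons of $Y$.

**Profiles.** A *fragment* is a tame $(G,B)$ in which $V(G)\setminus B$ is connected and has neighborhood $B$. A fragment of load at most $x$ has $|B|\le x+\gamma$.

An *$m$-profile* on $B$ is an $m$-tuple of states with boundaries contained in $B$. Its *$x$-cost* is the minimum of $\sum_j|S_j\setminus B|$ over all ways of writing it as
$$([G-S_1],\dots,[G-S_m])$$
for a **single** fragment $(G,B)$ of load at most $x$. If there is no such way, the cost is infinite.

Sum $2^{-\text{cost}}$ over all $m$-profiles on $B$. Let $\Psi(x,m)$ be the maximum of $1$ and these sums, over all $B$ with $|B|\le x+\gamma$. The cost of a concatenation is at least the sum of the costs of its parts. Therefore
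$$\Psi(x,m)\le\Psi(x,m')^{m/m'}\qquad\text{whenever }m'\text{ divides }m.\tag{3}$$
For $x\ge1$, let $m(x)$ be the largest power of two not exceeding $x^{1/4}$, and set
$$\psi(x)=\frac{\log_2\Psi(x,m(x))}{m(x)}.$$

**Lemma 14.** $\psi(x)=O(x)$.

*Proof.* Let $x$ be large, set $m=m(x)$, and fix $B$. By $(\ast\ast)$, there are $2^{O(mx\log x)}$ profiles. Those of cost at least $mx^{5/4}$ therefore contribute at most $1$ to the sum. For each other profile, choose $G,S_1,\dots,S_m$ attaining its cost, which is less than $x^{3/2}$.

*Step 1: making $G$ small.* Let $B^+=B\cup S_1\cup\dots\cup S_m$. While $G$ has more than $c_2(|B^+|+1)$ vertices, Lemma 12 gives a move on $(G,B^+)$. By the sandwich property and the connectivity of $G-B$, we may take it to contract a vertex $v\notin B^+$ into a neighbor $u\notin B$.

The result is again a fragment of load at most $x$. In each $G-S_j$, the operation is also a move: it is the same contraction if $u\notin S_j$, and the deletion of $v$ otherwise. So the profile is unchanged. We may thus assume that $G$ has $O(x^{3/2})$ vertices. Then $G-B$ has a tree decomposition whose bags are non-empty and have size at most $s=O(x^{3/4})$.

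*Step 2: splitting the load.* Some bag $Y$ has the property that every component $I$ of $G-B-Y$ satisfies
$$\lambda(G\langle I\rangle)\le(x+\gamma s)/2\le3x/4.$$
Otherwise, direct each node towards a component violating the first inequality. Two adjacent nodes then point at each other. Their violating components are distinct components of $G-B$ minus the intersection of the two bags, contradicting (2).

Let $I_1,\dots,I_p$ be the components of $G-B-Y$ with more than $\gamma$ neighbors. Their pieces are fragments, with loads $x_i\ge1$. Partition the other components into *groups* according to their neighborhoods. Let $B_0$ consist of the vertices of $B$ adjacent to $Y$ or to a group, and set $b=|B_0|$. By Lemma 3, applied to the subgraph induced by $B_0\cup Y$ and the groups, there are $O(b+s)$ groups.

Every component in a group has a neighbor in $Y$, since $G-B$ is connected. In the family used to prove (2), merge each such component into the singleton of one such neighbor. Every vertex of $B_0$ then contributes an additional unit to $e(\mathcal K)$. Hence
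$$b+\sum_ix_i\le x+\gamma s.\tag{4}$$

*Step 3: encoding the profile.* Number the vertices of $Y$. The *outline* consists of $G[B\cup Y]$, the set $B_0$, the neighborhoods of the groups, and the list of pairs $(N(I_i),x_i)$. The graph has $O(x)$ edges, and (4) gives $\sum_i|N(I_i)|\le\sum_i(x_i+\gamma)=O(x)$. So there are $2^{O(x\log x)}$ possible outlines.

Since similarity is preserved by gluing, the profile is determined by the outline and the following data:

- For each $j$, the set $S_j\cap(B_0\cup Y)$ and the state of the piece of each group after deleting $S_j$. These pieces have at most $\gamma$ boundary vertices, so there are $2^{O(m(b+s))}$ possibilities.
- For each $i$, the profile $([G\langle I_i\rangle-S_j])_{j\le m}$. These profiles also determine the rest of each $S_j\cap B$, as every vertex of $B\setminus B_0$ lies in some $N(I_i)$.

The $x_i$-costs of the latter profiles sum to at most the cost of the original one. Summing over all data gives
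$$\Psi(x,m)\le1+2^{O(x\log x)}\cdot\max_{\text{outlines}}\Big(2^{O(m(b+s))}\prod_i\Psi(x_i,m)\Big).$$
Each $m(x_i)$ divides $m$. Taking logarithms, dividing by $m$, and using (3), we obtain for some outline
$$\psi(x)\le O(b+x^{4/5})+\sum_i\psi(x_i).$$
Together with (4), this is the hypothesis of Lemma 4. ∎

**Lemma 15.** *For every boundaried graph $(G,B)$, the sets $S$ with $|S|\le k$ and $G-S\in\mathcal G$ give $2^{O(|B|+k)}$ different states $[G-S]$.*

*Proof.* Suppose first that $(G,B)$ is tame. Let $I_1,\dots,I_p$ be the components of $G-B$ with more than $\gamma$ neighbors, and let $x_i$ be their loads. By (2), $\sum_ix_i\le\gamma|B|$.

Give each state of the form $[G\langle I_i\rangle-S]$ the weight $2^{-t}$, where $t$ is the least value of $|S\cap I_i|$ attaining it. Let $w_i$ be the total weight. Every tuple of these states is realized in the single fragment $G\langle I_i\rangle$. Thus $w_i^m\le\Psi(x_i,m)$ for every $m$, and Lemma 14 gives $w_i\le2^{O(x_i)}$.

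The other components form $O(|B|+1)$ groups by neighborhood, each with $O(1)$ possible states. The state $[G-S]$ is determined by $S\cap B$ and the states of all these parts. So the number of states attained with $|S|\le k$ is at most
$$2^k\cdot2^{O(|B|+1)}\cdot\prod_iw_i=2^{O(|B|+k)}.$$

In general, start with the family of all sets $S$ in the statement, and perform three rounds of splitting. In each round, pick a member $X$ of each current subfamily, and split that subfamily according to the intersection with $B\cup X$. This gives $2^{O(|B|+k)}$ subfamilies.

Consider a final subfamily, and let $X_1,X_2,X_3$ be the sets picked on the way to it. All its members meet $B'=B\cup X_1\cup X_2\cup X_3$ in the same set $D$. For $i<j$ we have $X_j\cap X_i=D\cap X_i$, so the three sets $X_i\setminus D$ are pairwise disjoint.

We claim that $(G-D,B'\setminus D)$ is tame. Take a minor in which the boundary vertices stay distinct. Deleting the images of any one set $X_i\setminus D$ leaves a member of $\mathcal G$, and every edge survives one of these three deletions. So the minor has at most $3\delta=\gamma$ edges per vertex. We finish by applying the tame case and shrinking the boundary to $B\setminus D$. ∎

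### 5.2 The dynamic programming

The following lemma implies Theorem 2.

**Lemma 16.** *Let $(G,U,k')$ be an instance, given with a tree decomposition of width $w$ with $O(n)$ nodes and a bag $B$. In time $2^{O(w+k)}n$, one can compute a smallest solution for each state $[G-S]$ attained by a solution $S$.*

*Proof.* Make the decomposition nice, with root bag $B$. For a node $t$, let $G_t$ be the graph induced by the bags of its subtree, with the bag of $t$ as boundary. For each state attained by a solution for $G_t$, store a smallest such solution and a member of the state with $O(w+1)$ vertices. By Lemma 15, there are $2^{O(w+k)}$ entries.

At an introduce node, either add the new vertex to the stored graph or, if it is not forbidden, add it to the solution. At a forget node, shrink the boundary. At a join node, glue entries that delete the same vertices of the bag.

Discard candidates that exceed the budget or lie outside $\mathcal G$. Shrink the others by moves, using Lemma 12. Then keep one cheapest candidate per state, using Lemma 13. The tables are correct by induction, since gluing and shrinking the boundary preserve similarity. Each node takes time $2^{O(w+k)}$. ∎

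## 6 The general algorithm

In Subsection 6.1 we find irrelevant vertices in charts of height $O(k)$. In Subsection 6.2 we solve the problem in time $2^{O(k)}n^{O(1)}$, and in Subsection 6.3 we make the dependence on $n$ linear.

### 6.1 Finding an irrelevant vertex

**Lemma 17.** *For every constant $d$ there is $r_d=O(k)$ with the following property. Let $(G,U,k')$ be an instance, and let $(W,K)$ be a chart of $G-X-A$ of height at least $r_d$. Set $P=G\langle V(K)\rangle$. Suppose that $|A|\le a$, that $|X\cap V(P)|\le d$, and that $P-X\in\mathcal G$.*

*Then in time $2^{O(k)}|V(P)|^{O(1)}$ one can compute a safe refinement with fewer vertices. It only forbids or deletes vertices of $K$ and deletes edges incident with $K$. Moreover, for every old solution $S$, there is a new solution of size at most $|S|$ that agrees with $S$ outside $K$.*

*Proof.* By Lemma 7, applied in $P-X$, we may assume that $K$ comes with a tree decomposition of width $O(k)$. Take $q,\rho$ from Lemma 10 for $d+a$. Consider the disjoint rings
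$$R_j=V_{j\rho}\setminus V_{(j+1)\rho},\qquad0\le j\le k.$$
Let $G_j$ arise from $G$ by pinching $R_j$ alone, say at $C_i$. Let $I_j$ be what remains of $V_i\setminus Z_i$. Its neighborhood $B_j$ in $G_j$ has size at most $q+d+a$.

Go through all $j$, all $D\subseteq B_j$, and one fixed member $H$ of each equivalence class with boundary $B_j$. For each choice, use Lemma 16 to find, if it exists, a smallest set $S_0\subseteq I_j\setminus(U\cup R_j)$ of size at most $k$ with
$$(G_j\langle I_j\rangle\cup H)-D-S_0\in\mathcal G.$$
Mark its vertices. This marks $O(k^2)$ vertices in total, with a constant independent of $r_d$.

Choose $r_d=O(k)$ so large that the chart on $V_{(k+1)\rho}$ has more disjoint inner subwalls of height $2\rho+q+5$ than there are marks. One of them has an unmarked zone $Q$. Pinch the outer ring of $Q$ and forbid its remaining vertices. By (1), this is a refinement.

Let $S$ be an old solution. It avoids some $R_j$, and $G_j-S\in\mathcal G$. Take $D=S\cap B_j$, and take $H$ equivalent to $G_j-I_j-(S\setminus B_j)$. For this choice, $S\cap I_j$ was a candidate, so a set $S_0$ of no greater size was marked.

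Set $S'=(S\setminus I_j)\cup S_0$. By equivalence, $G_j-S'\in\mathcal G$. Since $S'$ avoids $R_j$, (1) gives $G-S'\in\mathcal G$. Finally, $Q\subseteq I_j$ is unmarked, so $S'$ avoids $Q$ and solves the new instance. ∎

### 6.2 Iterative compression and branching

**Lemma 18.** *Every instance can be solved in time $2^{O(k)}n^{O(1)}$.*

*Proof.* We may assume that a set $X_0$ with $|X_0|\le2k$ and $G-X_0\in\mathcal G$ is given. Indeed, iterative compression [RSV04] then finds such a set, using $n$ calls without forbidden vertices, or shows that there is no solution. After guessing and deleting the part of $X_0$ in the solution, we may also assume that $X_0\subseteq U$. Call the resulting graph $G^0$.

Suppose that this instance has a solution $S$, and let $X\supseteq X_0$. If $p$ disjoint connected sets of $G^0-X$ each have at least $d>2\delta$ neighbors in $X$, then
$$p\le k+\frac{\delta|X|}{d-2\delta}.\tag{5}$$
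Indeed, contract the $p'\ge p-k$ sets that avoid $S$. Count their edges to $X_0$ in $G^0-S$, and their edges to $X\setminus X_0$ in $G^0-X_0$. This gives $dp'\le2\delta p'+\delta|X|$.

Take $q,\rho$ from Lemma 10 for $2\delta+a$, and set
$$d=2\delta(1+q+a),\qquad x=2k+4k(q+a),\qquad p=3k+2+\delta x,\qquad r=\max(r_d,q+5).$$
The algorithm maintains a subgraph $G$ of $G^0$ and a set $X$, initially $X_0$. Each branching choice has a *price*. We explore only sequences of at most $4k$ choices with total price at most $2k$. Along these sequences, $|X|\le x$.

**Step 1.** Apply Proposition 6 to $G-X$ with a suitable height $O(k)$. If we obtain a tree decomposition, add $X$ to all bags and finish with Lemma 16.

Otherwise we obtain a set $A$ with $|A|\le a$ and, by Observation 5, two disjoint charts of $G-X-A$ of heights $r$ and $2p\rho+r$. Let $Q_1$ be the vertex set of the first, and let $Q_2$ be the zone $V_{p\rho}$ of the second. Both charts lie in one component of $G-X$.

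**Step 2** [*Irrelevant vertex case*]. If $Q_1$ or $Q_2$ has fewer than $d$ neighbors in $X$, apply Lemma 17 to its chart and return to Step 1.

**Step 3** [*Branching case*]. Consider the $p$ rings $V_{j\rho}\setminus V_{(j+1)\rho}$ around $Q_2$. Choose $2k+2$ of them that each have at most $2\delta$ neighbors in $X$. By (5), we may reject if this is impossible. Name them $R_0,\dots,R_{2k+1}$ from the outside in.

In branch $j$, pinch $R_j$, say at $C_i$, and forbid its remaining vertices. Add to $X$ the set $Z_i$ and the vertices of $A$ adjacent to $V_i$. The price of this choice is $\sqrt{\min(j,2k+1-j)}$.

**Running time.** The number of explored sequences is at most
$$2^{2k}\sum_{t=0}^{4k}\Big(2\sum_{j\ge0}2^{-\sqrt j}\Big)^t=2^{O(k)}.$$
Between two choices, Step 2 is applied at most $n$ times. The time bound follows.

**Correctness.** Every step is a refinement, so any returned set is a solution. Suppose now that a solution exists. We show that some successful sequence respects both limits.

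For the number of choices, we maintain a family $\mathcal K$ of disjoint connected sets of $G^0-X$. Each member has at least $d$ neighbors in $X$ in the graph $G^0$, and each component of the current $G-X$ meets at most one member. Initially $\mathcal K$ is empty, and Step 2 preserves these properties.

In Step 3, remove the member that meets the component of the charts, if there is one, and insert $Q_1$ and $Q_2$. The new vertices of $X$ lie in that component, avoid $Q_1\cup Q_2$, and separate $Q_1$ from $Q_2$ after pinching. So the properties persist, and $|\mathcal K|$ increases. After $t$ choices, (5) gives
$$t\le k+\frac{2k+t(q+a)}{2(q+a)}\le2k+\frac t2.$$
Hence $t\le4k$.

For the price, we follow a solution $S$. The function $\varphi(y)=y-\sqrt y$ is non-decreasing and superadditive on the non-negative integers. Let $\Phi$ be the sum of $\varphi(|S\cap C|)$ over the components $C$ of $G-X$. Then $0\le\Phi\le k$.

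In Step 2, we change $S$ as in Lemma 17. The change stays within one component and does not enlarge $S$, so $\Phi$ does not increase.

In Step 3, let $j\le k$ be the least index such that $S$ avoids $R_j$ or $R_{2k+1-j}$. Take that branch, at price $\sqrt j$. The set $S$ remains a solution. It meets the $j$ outermost and the $j$ innermost chosen rings. So the component is split into two parts containing $y_1,y_2\ge j$ vertices of $S$, and $\Phi$ drops by at least
$$\sqrt{y_1}+\sqrt{y_2}-\sqrt{y_1+y_2}\ \ge\ (2-\sqrt2)\sqrt j\ \ge\ \sqrt j/2.$$
The total price is therefore at most $2k$. ∎

### 6.3 The linear-time algorithm

We first show that a piece much larger than its boundary can be reduced without looking at the rest of the graph.

**Lemma 19.** *There is $\alpha=2^{O(k)}$, with $\alpha\ge2^k$, such that the following holds. Let $(G,U,k')$ be an instance, $I\subseteq V(G)$, and $X\subseteq N(I)$. Suppose that*
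$$|X|<h,\qquad G\langle I\rangle-X\in\mathcal G,\qquad|I|>\alpha(|N(I)|+1).$$
*Then in time $2^{O(k)}|I|^{O(1)}$ one can compute a safe refinement with fewer vertices. It changes only vertices of $I$ and edges incident with $I$.*

*Proof.* Let $P=G\langle I\rangle-X$ and $B=N(I)\setminus X$. Let $\beta=2^{O(k)}$ be sufficiently large, and set $\alpha=4\beta^{c_0}$. Lemma 11, applied to $(P,B)$ with parameter $\beta$, gives more than $|B|$ disjoint sets $J\subseteq I$.

Apply Proposition 6(1) to every $G[J]$, asking for the height that Lemma 8 needs to produce a chart of height $r_h$. If every $G[J]$ yields a wall, Lemma 8 gives such a chart inside $I$. It is also a chart of $G-X-A$, and Lemma 17 finishes the proof.

Otherwise some $G[J]$ has a tree decomposition with bags of size at most $w=O(k)$, where $w$ does not depend on $\beta$. The piece $G\langle J\rangle$ is tame. We use the bag-marking procedure of [KLP+16].

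Root the decomposition. Repeatedly mark a lowest node such that the vertices in the bags of its subtree, minus the bags already marked, contain a connected set with more than $\gamma$ neighbors in $N(J)$. Once a node is marked, no later such set meets the bags of its subtree. These sets are therefore disjoint, and Lemma 3 bounds the number of marked nodes by $\gamma|N(J)|$.

Close the marked nodes under lowest common ancestors, and let $Y$ be the union of their bags. Then $|Y|\le2\gamma w|N(J)|$, and every component of $G[J]-Y$ has at most $\gamma+2w$ neighbors in $G$. By Lemma 3, these components have $O(w(|N(J)|+1))$ distinct neighborhoods. So the components with some common neighborhood form a set $J'$ with
$$|N(J')|\le\gamma+2w\qquad\text{and}\qquad|J'|=\Omega(\beta/w).$$

Apply Lemma 16 to $G\langle J'\rangle$ with root bag $N(J')$, and let $M$ be the union of the returned solutions. By Lemma 15, $|M|=2^{O(k)}$, independently of $\beta$. In any solution for $G$, the part in this piece can be exchanged for the returned set with the same state. It is thus safe to forbid $J'\setminus M$.

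For large enough $\beta$, Lemma 12 applies to $G\langle J'\rangle$ with boundary $N(J')\cup M$. It gives a deletion or a contraction within $J'\setminus M$ that preserves equivalence. All these vertices are forbidden, so the operation does not change the set of solutions. ∎

*Proof of Theorem 1.* We start with $U=\emptyset$; the case of budget $0$ is covered by $k=1$ and $k'=0$. Reject if $G$ has more than $(\delta+k)n$ edges. Take $\alpha$ from Lemma 19, and set
$$e=k+2^k(k+h),\qquad n_0=8e\,\alpha^{c_0}=2^{O(k)}.$$
Below, $n$ denotes the current number of vertices.

**Step 1.** If $n\le n_0$, solve the instance by Lemma 18. This takes time $2^{O(k)}$.

**Step 2.** Run the algorithm of Lemma 11 on $(G,\emptyset)$. If it exceeds its time bound or fails to produce the promised sets, then $G$ is not a $k$-apex, and we reject. Otherwise we have at least $n/(4\alpha^{c_0})\ge2e$ sets $I$.

**Step 3** [*Branching case*]. List the $h$-element subsets of all the neighborhoods $N(I)$ and radix sort them. Suppose that some set $T$ occurs at least $k+h$ times. Then every solution meets $T$. Otherwise $T$, together with one component from each of $h$ sets $I$ avoiding the solution, would give a $K_{h,h}$-minor and hence a $K_h$-minor.

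In this case, branch on deleting a vertex of $T\setminus U$, decrease the budget, and return to Step 1. Reject if there is no such vertex or no budget is left.

**Step 4** [*Reduction case*]. Suppose that there is no such set $T$. For each $I$, search by brute force for a set $X\subseteq N(I)$ with $|X|<h$ and $G\langle I\rangle-X\in\mathcal G$.

A solution $S$ meets at most $k$ of the sets $I$, and at most $2^k(k+h)$ of them have $h$ or more neighbors in $S$. For all the others, $X=S\cap N(I)$ works. So we reject if the search fails more than $e$ times.

Otherwise, apply Lemma 19 to every set for which the search succeeded, and return to Step 1. The sets are disjoint and non-adjacent, so no application changes the piece of another set.

Every step preserves the answer, and a solution of the final instance, together with the vertices chosen in Step 3, solves the input.

One round takes time $2^{O(k)}n$, because all polynomial-time subroutines run on pieces of size $2^{O(k)}$. Step 3 produces at most $h^k$ branches in total and occurs at most $k$ times on each. Step 4 removes at least $n/(8\alpha^{c_0})$ vertices. The sizes of the graphs along one branch therefore sum to $2^{O(k)}$ times the input size, and the total running time is $2^{O(k)}\cdot n$. ∎

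## 7 Discussion and concluding remarks

**Dependence on the class.** The base of the exponential depends on $\mathcal G$, and we have not estimated it. Lemma 12 uses well-quasi-ordering, so our proof gives an algorithm for each fixed class but does not compute its constants from the obstructions. The constants in [GSW26], by contrast, are computable. It would be interesting to have explicit bounds for the moves of Section 4.

**Variants.** Both theorems were proved for the annotated problem, in which a prescribed set of vertices may not be deleted. Lemma 17 marks only one smallest partial solution of each type. New arguments are therefore needed to count solutions, or to minimize arbitrary weights under a cardinality bound.

**Kernelization.** Subsection 6.3 produces $2^{O(k)}$ annotated instances, each with $2^{O(k)}$ vertices. This does not settle whether a polynomial kernel exists, even for Vertex Planarization.
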